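\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\gh}{\hat{\mathfrak g}}
\newcommand{\gt}{\tilde{\mathfrak g}}
\newcommand{\kk}{\mathfrak k}
\newcommand{\s}{\mathfrak s}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Mb}{\overline M}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Quasi-particles in the Chevalley picture]{Quasi-particles in the Chevalley picture of affine Lie algebras and the Warnaar--Zudilin conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple Lie algebra $\g$ and every level we construct a quasi-particle basis of a standard module for the affinization of $\g$ twisted by the Chevalley involution. For $\mathfrak{sl}_2$ this is the principal picture, and the bases are those of Ko\v{z}i\'c and Primc. Comparison with the Weyl--Kac formula gives an Andrews--Gordon--Bressoud identity for every root system and every level. In type $A$ we obtain three conjectures of Warnaar and Zudilin. For all simply laced $\g$ we obtain a closed formula for the graded dimension of the principal subspace of every vacuum standard module.
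\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The first Rogers--Ramanujan identity is the case $\ell=3$ of the family
\begin{equation}\label{agb}
\sum_{n_1,\dots,n_k\ge0}\frac{q^{N_1^2+\dots+N_k^2}}{(q)_{n_1}\cdots(q)_{n_{k-1}}(q^e;q^e)_{n_k}}
=\frac1{(q)_\infty}\sum_{m\in\Z}(-1)^mq^{\frac{(\ell+2)m^2+(2-e)m}2}
\end{equation}
of Andrews \cite{A} and Bressoud \cite{Br}. Here $\ell\ge2$, $k=\lfloor\ell/2\rfloor$, $N_i=n_i+\dots+n_k$ and $(q)_n=(q;q)_n$, while $e=1$ for odd $\ell$ and $e=2$ for even $\ell$. The triple product identity turns the right side into a product.

By the work of Lepowsky, Milne and Wilson \cite{LM,LW}, this series counts the vacuum space of a level $\ell$ standard $\widehat{\mathfrak{sl}}_2$-module in the principal picture. Ko\v{z}i\'c and Primc \cite{KP} explained the shape of the left side. Using the fields of Meurman and Primc \cite{MP}, they built bases in which $n_p$ is the number of quasi-particles of charge $p$. For most highest weights their proof of linear independence takes the identities as input.

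The left side of \eqref{agb} has a natural analogue for any simply laced root system, with exponent $\frac12\sum_{a,b,i}C_{ab}N_i^{(a)}N_i^{(b)}$, where $C$ is the Cartan matrix. For $e=1$ this sum is the graded dimension of the principal subspace of the level $k$ vacuum module \cite{FS,Ge,BK}. Feigin and Stoyanovsky \cite{FS,St} evaluated it in type $A_{2n}$, as a character of $\widehat{\mathfrak{sp}}_{2n}$. In 2010 Warnaar and Zudilin \cite{WZ} conjectured an evaluation in type $A_{2n-1}$, companions with linear terms in all types $A_{N-1}$, and analogues for $e=2$. They proved the conjectures with $e=1$ for $k=1$. Bartlett and Warnaar \cite{BW} later found identities of this kind with sums of Hall--Littlewood polynomials on the left. To our knowledge the conjectures have remained open in general, and no evaluation has been proposed for arbitrary root systems.

In this paper we show that all these identities come from the construction of \cite{KP}, once it is carried out for an arbitrary simple Lie algebra $\g$. The principal automorphism of $\mathfrak{sl}_2$ is also its Chevalley involution, and it is the Chevalley involution $\sigma$ that we keep in higher rank. Let $\gh$ be the $\sigma$-twisted affinization of $\g$. For each level $\ell$ we construct a basis of a standard $\gh$-module out of quasi-particles attached to the simple roots (Theorem \ref{basis}). The resulting identity (Theorem \ref{identity}) is
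\begin{equation}\label{intro}
\sum_{n}\frac{q^{\frac12n^TAn}}{\prod_{a,p}(q_{ap};q_{ap})_{n_{ap}}}
=\frac1{\dim S\cdot(q)_\infty^{|\Delta_+|}}\sum_{w\in W_\kk\backslash\widehat W}\varepsilon(w)P(wv)\,q^{\frac{|wv|^2-|v|^2}{\ell+h^\vee}}.
\end{equation}
On the left, $\nu_a=2/\langle\alpha_a,\alpha_a\rangle$, the charges of color $a$ are the integers $1\le p\le\nu_a\ell/2$, the indices $n_{ap}$ run over the nonnegative integers, and
\begin{equation}\label{A}
A_{ap,bp'}=\langle\alpha_a,\alpha_b\rangle\min(\nu_bp,\nu_ap'),\qquad
q_{ap}=\begin{cases}q^2&\text{if }p=\nu_a\ell/2,\\ q&\text{otherwise.}\end{cases}
\end{equation}
On the right, $P$ is Weyl's dimension polynomial for $\kk=\g^\sigma$, and $\widehat W$ is the Weyl group of $\gh$. The $\kk$-module $S$ is trivial for even $\ell$ and is the top of a level one module for odd $\ell$, and $v$ is its highest weight plus $\rho_\kk$. For $\g=\mathfrak{sl}_2$ this is \eqref{agb}. For $\g=\mathfrak{sl}_N$, together with a version with linear terms, it gives Conjectures 1.1, 2.2 and 2.4 of \cite{WZ} (Corollary \ref{wz}).

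The proof rests on two observations. First, when $\gh$ is filtered by the height of roots, it contracts to a Heisenberg algebra acting on the nilpotent current algebra $\mathfrak n[t^{\pm1}]$. The relations of \cite{MP} at level $\ell$ then become the Feigin--Stoyanovsky relations at half that level, and this gives a spanning set. Second, an untwisted module of level one is a $\gh$-module of level two. On it the basic field of $\gh$ is $e_a(z)+f_a(-z)$, so leading terms of quasi-particles are lattice vertex operators. This gives linear independence, with no $q$-series identity as input.

Several ingredients are borrowed. Contracting a simple Lie algebra to $\mathfrak n$ is Stoyanovsky's idea \cite{St}, which he applied to $\mathfrak{sp}_{2n}$. Section \ref{s4} adapts the functional model of \cite{FS} (see also \cite{AKS}). The difference conditions are of Georgiev's type \cite{Ge}, and the matrix \eqref{A} is known from \cite{KNS,Bu}. The leading terms in Section \ref{s5} are close to Georgiev's projections and to the bases of \cite{MPe}.

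We treat one distinguished standard module at each level, and some further modules in the simply laced case; we do not treat all highest weights. In higher rank the right side of \eqref{intro} has the form of Macdonald's $\eta$-function identities, and we do not claim that it is a product. For recent generalizations that keep the product side, see \cite{HLO,BKP}.

\section{The Chevalley picture of $\gh$ and standard modules}

Let $\g$ be a complex simple Lie algebra of rank $r$, with positive roots $\Delta_+$, simple roots $\alpha_a$ and Chevalley generators $e_a,f_a,h_a$, $1\le a\le r$. Long roots have square length $2$. Put $c_{ab}=\alpha_b(h_a)=\nu_a\langle\alpha_a,\alpha_b\rangle$. We write $a\sim b$ if $c_{ab}<0$, and call $a$ short if $\nu_a>1$.

Let $\sigma$ be the involution with $\sigma e_a=f_a$ and $\sigma h_a=-h_a$. Its eigenspaces $\kk$ and $\mathfrak p$, for the eigenvalues $1$ and $-1$, have dimensions $|\Delta_+|$ and $|\Delta_+|+r$. Set
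$$\gh=\kk\otimes\C[t^{\pm2}]\oplus\mathfrak p\otimes t\C[t^{\pm2}]\oplus\C c,\qquad
[xt^m,yt^n]=[x,y]t^{m+n}+\tfrac m2\langle x,y\rangle\delta_{m+n,0}\,c.$$
This is an affine Kac--Moody algebra \cite[Chapter 8]{K}. It has a basis consisting of $c$ and
$$B_a(n)=h_at^n\quad(n\text{ odd}),\qquad X_\beta(n)=(e_\beta+(-1)^n\sigma e_\beta)t^n\quad(\beta\in\Delta_+,\ n\in\Z),$$
where $e_\beta$ is a root vector. With $X_a=X_{\alpha_a}$ we have
\begin{equation}\label{BX}
[B_a(m),X_b(n)]=c_{ab}X_b(m+n).
\end{equation}
The $B_a(n)$ and $c$ span a Heisenberg algebra $\s$. Let $\s_-$ be the span of the $B_a(n)$ with $n<0$. The algebra $U(\s_-)$ has character $F^r$, where $F=(q;q^2)_\infty^{-1}$.

Our modules are graded by nonnegative integers, with $xt^n$ of degree $-n$. The component of degree zero is the \emph{top}, and $\ch$ denotes graded dimension. A standard module is determined by its level and its top, which is an irreducible $\kk$-module.

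For each $a$ the elements $B_a(n),X_a(n),\nu_ac$ span a subalgebra $\gh_a$. They satisfy the relations of $B(n),X(n),c$ in the principal picture of $\widehat{\mathfrak{sl}}_2$ \cite[Section 2]{KP}. In the standard $\gh_a$-module $L(l_0\Lambda_0+l_1\Lambda_1)$ the highest weight vector has $X_a(0)$-eigenvalue $(l_1-l_0)/2$, and all other eigenvalues differ from it by even integers. The two lowering generators of $\gh_a$ are $\frac12(B_a(-1)\mp X_a(-1))$.

From now on fix a level $\ell\ge1$ and put
$$k=\lfloor\ell/2\rfloor,\qquad\ell_a=\nu_a\ell,\qquad k_a=\lfloor\ell_a/2\rfloor.$$
We realize our modules inside tensor products of level one modules.

Embed $\g$ by folding in a simply laced algebra $\gt$, with $\gt=\g$ if $\g$ is simply laced. Above the node $a$ lie pairwise non-adjacent nodes $a^1,\dots,a^{\nu_a}$, and $e_a=\sum_ie_{a^i}$. If $a\sim b$ are both short, then $a^i$ is adjacent to $b^j$ exactly when $i=j$. If $a\sim b$ and $b$ is long, then every $a^i$ is adjacent to $b^1$.

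Let $\lambda$ be a weight of $\gt$ with $\langle\lambda,\alpha\rangle\in\{0,\pm1\}$ for all roots $\alpha$. Denote by $L_\lambda$ the level one standard module of the \emph{untwisted} affinization of $\gt$ whose top contains $e^\lambda$, in its lattice realization \cite{FLM}. By restriction, $L_\lambda$ is a $\gh$-module of level two.

For odd $\ell$ we need one more factor. Let $\tau$ be the diagram involution of $\gt$ which interchanges $a^1$ and $a^{\nu_a}$ for each $a$. Let $\vartheta$ be the involution of $\gt$ which interchanges $e_x$ and $f_{\tau x}$ for every node $x$. It restricts to $\sigma$ on $\g$, and it is a lift of the isometry $-\tau$ of the kind used in \cite{L}. The construction of \cite{L} gives a level one standard module $\mathcal S$ for the $\vartheta$-twisted affinization of $\gt$, whose top is annihilated by all $h_{a^1}-h_{a^{\nu_a}}$. If $\g$ is simply laced, any level one standard $\gh$-module will do. Let $S$ be an irreducible $\kk$-submodule of the top of $\mathcal S$. For even $\ell$ put $\mathcal S=S=\C$.

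For odd $\ell$ and short $a$, the operators
\begin{equation}\label{half}
e_a^*(n)=(e_{a^1}+(-1)^nf_{a^{\nu_a}})t^n,\quad
f_a^*(n)=(f_{a^1}+(-1)^ne_{a^{\nu_a}})t^n,\quad
h_a^*(n)=(h_{a^1}-(-1)^nh_{a^{\nu_a}})t^n
\end{equation}
define on $\mathcal S$ a level one action of the untwisted affinization of $\mathfrak a$. Here $\mathfrak a$ is the Lie algebra of type $A$ whose diagram consists of the short nodes; in all other cases put $\mathfrak a=0$. The top of $\mathcal S$ has $\mathfrak a$-weight zero, so $\mathfrak a$ annihilates it. On $\mathcal S$ we have
\begin{equation}\label{halfX}
X_a(n)=e_a^*(n)+(-1)^nf_a^*(n)\quad(\nu_a=2),\qquad
X_a(n)=e_a^*(n)+(-1)^nf_a^*(n)+X_{a^2}(n)\quad(\nu_a=3).
\end{equation}

Write $\lambda_a=\langle\lambda,\alpha_a\rangle$. If $\g$ is simply laced and $\ell$ is odd, we allow any $\lambda$ as above such that
\begin{equation}\label{adm}
\lambda_a=1\ \text{ and }\ b\sim a\quad\text{imply}\quad\lambda_b=-1.
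\end{equation}
\emph{In all other cases we take $\lambda=0$.} Let $J=\{a:\lambda_a=1\}$. No two nodes of $J$ are adjacent. For $\eta\in\{\pm1\}^J$ put
$$u_\eta=\prod_{a\in J}(1+\eta_af_a)\,e^\lambda,\qquad S_\eta=\{s\in S:X_a(0)s=\tfrac12\eta_as\text{ for }a\in J\}.$$
Then $X_a(0)u_\eta=\eta_au_\eta$ for $a\in J$. Also $S=\bigoplus S_\eta$, because each $\gh_a$ with $a\in J$ has level one on $\mathcal S$. Define
$$V=L_\lambda^{\otimes k}\otimes\mathcal S,\qquad\Omega=\bigoplus_\eta u_\eta^{\otimes k}\otimes S_\eta,\qquad M=U(\gh)\,\Omega\subset V.$$
The $\gh$-module $V$ has level $\ell$ and is unitary. Hence $M$ is a direct sum of standard modules, both for $\gh$ and for each $\gh_a$. For $\lambda=0$ we have $\Omega\cong S$, and \emph{$M$ is the standard module of level $\ell$ with top $S$}.

Put $\epsilon_a=\exp\pi i(\ell_a/2-X_a(0))$. It acts as $(-1)^{l_0}$ on a $\gh_a$-summand $L(l_0\Lambda_0+l_1\Lambda_1)$. In the copy of $SL_2$ attached to $a$ we have $\exp\pi i(e_a+f_a)=\exp\pi ih_a$. Therefore $\epsilon_a$ commutes with $\s$, and $\epsilon_aX_\beta(n)=(-1)^{\beta(h_a)}X_\beta(n)\epsilon_a$.

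\begin{lem}\label{top}
The space $\Omega$ lies in the top of $V$, has dimension $\dim S$, and satisfies:
\begin{enumerate}
\item[(a)] $\epsilon_a\Omega=\Omega$;
\item[(b)] $X_a(n)\Omega\subset\Omega+B_a(-1)\Omega$ for $n\ge-\lambda_a$;
\item[(c)] $X_a(0)\Omega=0$ if $\ell_a$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
For $\lambda=0$ the space $\Omega$ is a $\kk$-submodule of the top, which gives (a) and (b). In case (c) we have $\lambda=0$, and either $\Omega$ is the trivial module or $\nu_a=2$ and \eqref{halfX} applies.

Now let $\lambda\ne0$. The operator $\exp\pi iX_a(0)$ maps $u_\eta$ to $\pm u_{\eta'}$ and $S_\eta$ to $S_{\eta'}$, where $\eta'_b=(-1)^{c_{ab}}\eta_b$. This proves (a).

Positive modes annihilate the top, which proves (b) for $\lambda_a=-1$. If $\lambda_a=0$, then by \eqref{adm} the node $a$ is not adjacent to $J$. So $X_a(0)$ annihilates $u_\eta$ and preserves $S_\eta$. If $\lambda_a=1$, then $X_a(0)$ acts on $u\in u_\eta^{\otimes k}\otimes S_\eta$ as $\eta_a\ell/2$. Thus $u$ is a highest weight vector for $\gh_a$ with $l_0=0$ or $l_1=0$, and $X_a(-1)u=\pm B_a(-1)u$.
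\end{proof}

\section{Quasi-particles in the Chevalley picture}

Put $X_a(z)=\sum_nX_a(n)z^{-n}$, and use the same convention for all fields. The variable $z$ is $\zeta^{-1}$ in the notation of \cite{KP,MP}. Since $(z+w)^2[X_a(z),X_a(w)]=0$, the field
\begin{equation}\label{Xp}
X_a^{(p)}(z)=\sum_nX_a^{(p)}(n)z^{-n}=\lim_{z_i\to z}\ \prod_{i<j}\frac{(z_i+z_j)^2}{z_iz_j}\,X_a(z_1)\cdots X_a(z_p)
\end{equation}
is well defined on $V$, with $X_a^{(0)}=1$. Its coefficients are the \emph{quasi-particles of color $a$ and charge $p$}. Let
$$E_a^\pm(z)=\exp\Big(\mp2\sum_{n>0\text{ odd}}B_a(\pm n)z^{\mp n}/n\Big).$$
The next result is \cite[Theorem 6.6]{MP}, also recalled in \cite[Section 6]{KP}, applied to each $\gh_a$-summand of $M$.

\begin{pro}\label{mp}
Let $p,p'\ge0$ and $p+p'=\ell_a$. There is a nonzero constant $\xi$, equal to $1$ if $p=p'$, such that on $M$
$$X_a^{(p)}(z)=\xi\,E_a^-(z)X_a^{(p')}(-z)E_a^+(z)\,\epsilon_a.$$
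\end{pro}

Filter $\gh$ by giving $\s$ filtration degree $0$ and $X_\beta(n)$ filtration degree $\operatorname{ht}\beta$. In the bracket $[X_\beta(m),X_\gamma(n)]$, the terms coming from $[e_\beta,\sigma e_\gamma]$ and $[\sigma e_\beta,e_\gamma]$, as well as the central term, have degree less than $\operatorname{ht}(\beta+\gamma)$. Hence
$$\operatorname{gr}\gh\cong\s\ltimes\mathfrak n[t^{\pm1}],\qquad\mathfrak n=\bigoplus_{\beta\in\Delta_+}\C e_\beta,$$
where the symbol of $X_\beta(n)$ is $e_\beta t^n$. We write $x_a(n)$ for the symbol of $X_a(n)$.

Let $U_{(D)}$ be the induced filtration of $U(\gh)$, and put
$$M_{(D)}=U_{(D)}\Omega,\qquad\Mb_D=M_{(D)}/M_{(D-1)},\qquad\Mb=\bigoplus_D\Mb_D.$$
Then $\Mb$ is a $\operatorname{gr}\gh$-module generated by $\Omega$. The $x_a(n)$ generate $\mathfrak n[t^{\pm1}]$. So, by \eqref{BX}, the space $\Mb_D$ is spanned by $\s_-\Mb_D$ and the vectors $x_{a_1}(n_1)\cdots x_{a_D}(n_D)u$ with $u\in\Omega$. The modes of $x_a(z)$ commute with one another, and the symbol of $X_a^{(p)}(z)$ is $2^{p(p-1)}x_a(z)^p$.

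\begin{lem}\label{rel}
The following relations hold in $\Mb$, for $u\in\Omega$:
\begin{enumerate}
\item[(a)] $x_a(z)^{k_a+1}=0$;
\item[(b)] $x_a(z)u\in z^{1+\lambda_a}\Mb[[z]]$;
\item[(c)] $x_a(z)^{p}u=(-1)^pE_a^-(z)\,x_a(-z)^pu$ if $p=\ell_a/2$ is an integer.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{top}(a), $\epsilon_a$ preserves each $M_{(D)}$, and so do the coefficients of $E_a^\pm(z)$. For $p=k_a+1$ we have $p'<p$ in Proposition \ref{mp}, which gives (a). Part (b) is Lemma \ref{top}(b). For (c) take $p=p'$, and note that $\epsilon_au=(-1)^pu$ by Lemma \ref{top}(c).
\end{proof}

\section{Relations for quasi-particles}\label{s4}

In this section we fix $u\in\Omega$ and a linear functional $f$ on $\Mb_D$ which is supported in a single degree and vanishes on $\s_-\Mb_D$. We also fix variables $z_1,\dots,z_D$ with colors $b_1\le\dots\le b_D$, and put
$$\Phi=\prod_{i<j,\ b_i\sim b_j}(z_i-z_j)\cdot\big\langle f,\,x_{b_1}(z_1)\cdots x_{b_D}(z_D)u\big\rangle.$$

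\begin{lem}\label{wheel}
The series $\Phi$ is a polynomial, symmetric in the variables of each color and divisible by $\prod_iz_i^{1+\lambda_{b_i}}$. It vanishes in each of the following cases:
\begin{enumerate}
\item[(a)] $k_a+1$ variables of color $a$ coincide;
\item[(b)] $a\sim b$, and $1-c_{ab}$ variables of color $a$ coincide with a variable of color $b$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x,y\in\mathfrak n$ the currents satisfy $(z-w)x(z)y(w)=(z-w)y(w)x(z)$, and the value of this expression at $z=w$ is $w[x,y](w)$. Currents of equal or non-adjacent colors commute. So the order of the fields in $\Phi$ is immaterial, and any one of them may be moved next to $u$. By Lemma \ref{rel}(b) and homogeneity, $\Phi$ is a polynomial with the stated symmetry and divisibility.

Part (a) is Lemma \ref{rel}(a). In (b), setting the variables equal one at a time produces the current of $(\operatorname{ad}e_a)^{1-c_{ab}}e_b$, which is zero.
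\end{proof}

A \emph{charge type} is a sequence $\pi=((a_1,p_1),\dots,(a_s,p_s))$ with $p_i\ge1$, in which the colors weakly increase and the charges weakly increase within each color. Write $A_{ij}=A_{a_ip_i,a_jp_j}$, as in \eqref{A}, and set
$$\mathcal D_\pi(y)=\prod_iy_i^{p_i(1+\lambda_{a_i})}\prod_{i<j}(y_i-y_j)^{A_{ij}}.$$
Rational functions are expanded in the region $|y_1|\gg\dots\gg|y_s|$.

Suppose that the total charge of each color in $\pi$ equals the number of variables of that color. Let $\Phi_\pi(y)$ be obtained from $\Phi$ by setting, for each $i$, a block of $p_i$ variables of color $a_i$ equal to $y_i$. Then
$$G_\pi(y):=\big\langle f,\,x_{a_1}(y_1)^{p_1}\cdots x_{a_s}(y_s)^{p_s}u\big\rangle=\Phi_\pi(y)\prod_{i<j,\ a_i\sim a_j}(y_i-y_j)^{-p_ip_j}.$$
Reordering the fields changes the region of expansion but not the rational function.

\begin{lem}\label{factor}
If $\Phi\ne0$, there is a charge type $\pi$ with all $p_i\le k_{a_i}$ such that $G_\pi=\mathcal D_\pi\,g$, where $g$ is a nonzero polynomial with the following properties:
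\begin{enumerate}
\item[(a)] $g$ is symmetric in $y_i,y_j$ whenever $(a_i,p_i)=(a_j,p_j)$;
\item[(b)] $g$ is even in $y_i$ whenever $p_i=\ell_{a_i}/2$.
\end{enumerate}
\end{lem}

\begin{proof}
A charge type gives one partition for each color. Order types by the product of the lexicographic orders on these partitions, and let $\pi$ be maximal with $\Phi_\pi\ne0$. By Lemma \ref{wheel}(a) all $p_i\le k_{a_i}$. We bound the order of $G_\pi$ along each diagonal.

\emph{Blocks of the same color $a$.} Specialize the other colors as in $\pi$. Then specialize the blocks of color $a$ one at a time, in decreasing order of size. Suppose a block of size $p$ has just been set equal to $y$, and let $z$ be a variable of color $a$ that is still free. The restriction to $z=y$ is a specialization of larger type, so it vanishes. By symmetry, the $y$-derivative of this restriction is $p+1$ times the $z$-derivative at $z=y$, so the latter vanishes too. Hence $(z-y)^2$ is a factor, for each free $z$ of color $a$. It follows that $\Phi_\pi$ is divisible by $(y_i-y_j)^{2\min(p_i,p_j)}=(y_i-y_j)^{A_{ij}}$ whenever $a_i=a_j$.

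\emph{Blocks of adjacent colors $a,b$, of sizes $p,p'$.} Let $w$ be a variable of the second block. Expand $\Phi$ in the differences $z-w$, where $z$ runs over the first block. By Lemma \ref{wheel}(b), each monomial contains all but at most $-c_{ab}$ of these differences. So setting the first block equal to $y$ produces a factor $(y-w)^{\max(0,\,p+c_{ab})}$, for each $w$. Thus $G_\pi$ has a pole of order at most $-c_{ab}p'$ on this diagonal. Exchanging the roles of the blocks gives the bound $-c_{ba}p$. The smaller of the two bounds is $-A_{ap,bp'}$.

Together with Lemma \ref{wheel}, this shows that $g=G_\pi/\mathcal D_\pi$ is a nonzero polynomial satisfying (a).

Finally, let $p_i=\ell_{a_i}/2$, so that $\lambda=0$. By \eqref{BX},
$$x_b(w)E_a^-(z)=\Big(\frac{w-z}{w+z}\Big)^{c_{ab}}E_a^-(z)\,x_b(w),$$
and $f\circ E_a^-(z)=f$. Move the $i$-th field next to $u$ and apply Lemma \ref{rel}(c). We get
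$$G_\pi=(-1)^{p_i}\prod_{j\ne i}\Big(\frac{y_j-y_i}{y_j+y_i}\Big)^{c_{a_ia_j}p_j}\,G_\pi\big|_{y_i\mapsto-y_i}.$$
Since $p_j\le\nu_{a_j}\ell/2$, formula \eqref{A} gives $A_{ij}=c_{a_ia_j}p_j$. So $\mathcal D_\pi$ satisfies the same equation, and (b) follows.
\end{proof}

\section{Quasi-particle bases of standard modules}\label{s5}

Let $\pi$ be a charge type with all $p_i\le k_{a_i}$. A sequence $m=(m_1,\dots,m_s)$ of nonnegative integers is \emph{admissible} for $\pi$ if
\begin{align}
&(a_i,p_i)=(a_{i+1},p_{i+1})\quad\text{implies}\quad m_i\ge m_{i+1},\tag{Q1}\\
&p_i=\ell_{a_i}/2\quad\text{implies that}\quad m_i\text{ is even}.\tag{Q2}
\end{align}
For such $m$ put
\begin{equation}\label{deg}
X_{\pi,m}=X_{a_1}^{(p_1)}(-d_1)\cdots X_{a_s}^{(p_s)}(-d_s),\qquad d_i=p_i(1+\lambda_{a_i})+\sum_{j>i}A_{ij}+m_i.
\end{equation}
For $\mathfrak{sl}_2$ these are the difference, initial and parity conditions of \cite{KP}. Fix a basis of $\Omega$ consisting of vectors $u_\eta^{\otimes k}\otimes s$ with $s\in S_\eta$.

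\begin{thm}\label{basis}
The vectors
\begin{equation}\tag{Q}\label{Q}
\mathbf b\,X_{\pi,m}\,u
\end{equation}
form a basis of $M$. Here $\mathbf b$ runs over the monomials in the $B_a(n)$ with $n<0$, the pair $(\pi,m)$ runs over the charge types with $p_i\le k_{a_i}$ and their admissible sequences, and $u$ runs over the basis of $\Omega$.
\end{thm}

\begin{proof}
\emph{Step 1: spanning.} It suffices to show that the symbols of the vectors $X_{\pi,m}u$ of total charge $D$ span $\Mb_D/\s_-\Mb_D$. Otherwise some nonzero functional $f$ as in Section \ref{s4} annihilates all of them. For a suitable $u$ in the basis and suitable colors we have $\Phi\ne0$. Take $\pi$ and $g$ from Lemma \ref{factor}.

The lexicographically largest monomial $y^m$ of $g$ has an admissible exponent $m$. The largest monomial of $\mathcal D_\pi g$ is then $\prod_iy_i^{d_i}$, with $d_i$ as in \eqref{deg}. Its coefficient is nonzero. It is also a multiple of the value of $f$ on the symbol of $X_{\pi,m}u$, which is a contradiction.

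\emph{Step 2: leading terms.} Use the superscript $[j]$ for operators on the $j$-th factor $L_\lambda$ of $V$. Then
\begin{equation}\label{sum}
X_a(z)=\sum_{j=1}^k\sum_{i=1}^{\nu_a}\Big(e^{[j]}_{a^i}(z)+f^{[j]}_{a^i}(-z)\Big)+X_a(z)\big|_{\mathcal S},
\end{equation}
where for short $a$ and odd $\ell$ the last term is split as in \eqref{halfX}. Let $Y_{a,1},\dots,Y_{a,k_a}$ be the currents
$$e^{[1]}_{a^1},\dots,e^{[1]}_{a^{\nu_a}},\ \dots,\ e^{[k]}_{a^1},\dots,e^{[k]}_{a^{\nu_a}},$$
followed by $e_a^*$ if $a$ is short and $\ell$ is odd. Their roots $\delta_{a,p}$, taken over all $a$ and $p$, are the simple roots of $\gt^{\oplus k}\oplus\mathfrak a$. Put $\gamma_{a,p}=\delta_{a,1}+\dots+\delta_{a,p}$. The adjacency rules for $\gt$ give
\begin{equation}\label{gram}
\langle\gamma_{a,p},\gamma_{b,p'}\rangle=A_{ap,bp'}.
\end{equation}

Grade $V$ by a real linear function $\varphi$ of the weights of $\gt^{\oplus k}\oplus\mathfrak a$, chosen so that $\varphi(\delta_{a,1})>\dots>\varphi(\delta_{a,k_a})>0$ for each $a$. The $B_a(n)$ have $\varphi$-degree zero. Every summand of \eqref{sum} other than the $Y_{a,p}$ has $\varphi$-degree at most zero.

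Any two summands $Y,Y'$ of \eqref{sum} satisfy $(z+w)^2[Y(z),Y'(w)]=0$. So the limit \eqref{Xp} can be taken term by term. A term that contains some $Y_{a,j}$ twice vanishes, because $Y_{a,j}(z)^2=0$ at level one. Hence for $p\le k_a$ the component of $X_a^{(p)}(z)$ of highest $\varphi$-degree is a nonzero multiple of
$$\Gamma_{a,p}(z)=Y_{a,1}(z)\cdots Y_{a,p}(z).$$
The highest component of $u=u_\eta^{\otimes k}\otimes s$ is $u^+=(e^\lambda)^{\otimes k}\otimes s$. It is therefore enough to prove the linear independence of the vectors obtained from \eqref{Q} by replacing $X_a^{(p)}$ with $\Gamma_{a,p}$ and $u$ with $u^+$. Different charge types give different weights, so we may fix $\pi$.

\emph{Step 3: linear independence.} The $Y_{a,j}$ are level one vertex operators. By \eqref{gram},
\begin{equation}\label{prod}
\Gamma_{a_1,p_1}(y_1)\cdots\Gamma_{a_s,p_s}(y_s)\,u^+=\mathcal D_\pi(y)\prod_{i=1}^sH_{a_i,p_i}(y_i)\cdot u^+_\pi,
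\end{equation}
where
$$H_{a,p}(y)=\exp\Big(\sum_{n>0}\gamma_{a,p}(-n)y^n/n\Big)=\sum_{n\ge0}H_{a,p;n}\,y^n,$$
and $u^+_\pi$ is an extremal vector obtained from $u^+$ by a lattice translation. The vectors $u_\pi^+$ belonging to different $u$ are linearly independent.

Let $R$ be the polynomial ring of all Heisenberg creation operators on $V$. It is generated by the negative modes of the Cartan subalgebra of $\gt$ on the factors $L_\lambda$ and on $\mathcal S$. The annihilation operators preserve the span of the coefficients of \eqref{prod}, and $u_\pi^+$ has the lowest degree in this span. So they kill $u_\pi^+$. Hence the $u_\pi^+$ are linearly independent over $R$.

By \eqref{half} and \eqref{sum}, the elements $\gamma_{a,p}(-n)$ and $B_a(-n)$ of $R$ are linearly independent, with one exception: $B_a(-n)=\gamma_{a,p}(-n)$ when $p=\ell_a/2$ and $n$ is odd. Let $R'$ be the quotient of $R$ by the ideal generated by $\s_-$. In $R'$ we have $H_{a,p;n}=0$ for $p=\ell_a/2$ and odd $n$, and the remaining $H_{a,p;n}$ with $n\ge1$ are algebraically independent. Thus the products $H_m=\prod_iH_{a_i,p_i;m_i}$, for admissible $m$, are linearly independent in $R'$.

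The coefficient of $\prod_iy_i^{d_i}$ in $\mathcal D_\pi\prod_iH_{a_i,p_i}(y_i)$ is $H_m$ plus a finite linear combination of products $H_{m'}$ with $m'$ lexicographically larger than $m$. In $R'$ each such $H_{m'}$ is either zero or equal to $H_{m''}$ for an admissible $m''\ge m'$. By triangularity these coefficients, for admissible $m$, are linearly independent in $R'$. Since $R$ is a polynomial ring over $U(\s_-)$, they are linearly independent over $U(\s_-)$ in $R$. This completes the proof.
\end{proof}

\begin{rem}
For $\g=\mathfrak{sl}_2$, Steps 2 and 3 apply to every highest weight $l_0\Lambda_0+l_1\Lambda_1$. Say $l_0\le l_1$. Take the vacuum vector in the first $l_0$ factors, the vector $(1+f)e^\omega\in L_\omega$ in the other $k-l_0$ factors ($\omega$ is the fundamental weight), and for odd $\ell$ a top vector of $\mathcal S$ with $X(0)=\frac12$. Their product is a highest weight vector of the required weight. The only change is that the exponent $p(1+\lambda_a)$ becomes $p+\max(0,p-l_0)$, which is the initial condition of \cite[Section 6]{KP}. So all the bases constructed there are linearly independent for vertex operator reasons alone. In \cite[Section 8]{KP} such a proof was obtained, by another method, for $|l_0-l_1|=1$.
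\end{rem}

\section{The Rogers--Ramanujan-type identities}

Let $\mathfrak t$ be a Cartan subalgebra of $\kk$, and give $\mathfrak t^*$ the form induced from $\g$. Let $\Delta_+(\kk)$, $W_\kk$ and $\rho_\kk$ be the positive roots, the Weyl group and the Weyl vector of $\kk$. Put
$$P(v)=\prod_{\alpha\in\Delta_+(\kk)}\frac{\langle v,\alpha\rangle}{\langle\rho_\kk,\alpha\rangle},\qquad\kappa=\ell+h^\vee,$$
where $h^\vee$ is the dual Coxeter number of $\g$. Let $\widehat W$ be the group generated by the reflections in the hyperplanes
\begin{equation}\label{hyp}
\langle v,\alpha\rangle=m\kappa/2,
\end{equation}
where $\alpha$ is a nonzero $\mathfrak t$-weight of $\kk$ if $m$ is even, and of $\mathfrak p$ if $m$ is odd. Let $\varepsilon$ be its sign character, and define
$$\Theta(v)=\sum_{w\in W_\kk\backslash\widehat W}\varepsilon(w)P(wv)\,q^{(|wv|^2-|v|^2)/\kappa}.$$

\begin{lem}\label{wk}
A standard module of level $\ell$ whose top has highest weight $\mu$ has character $F^r\,(q)_\infty^{-|\Delta_+|}\,\Theta(\mu+\rho_\kk)$.
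\end{lem}

\begin{proof}
This is a specialization of the Weyl--Kac formula \cite[Theorem 10.4]{K}. The real roots of $\gh$ are the $\alpha+m\delta$ with $(\alpha,m)$ as in \eqref{hyp}. The highest weight plus the affine Weyl vector restricts to $v=\mu+\rho_\kk$ on $\mathfrak t$ and takes the value $\kappa$ on $c$. At this level the Weyl group of $\gh$ acts on $\mathfrak t^*$ as $\widehat W$. By invariance of the form, the term of $w$ has degree $(|wv|^2-|v|^2)/\kappa$.

Group the terms into $W_\kk$-cosets and apply Weyl's dimension formula. The rest of the denominator is
$$(q^2;q^2)_\infty^{\dim\kk}(q;q^2)_\infty^{\dim\mathfrak p}=(q)_\infty^{|\Delta_+|}F^{-r}.\qedhere$$
\end{proof}

\begin{thm}\label{identity}
Let $\g$ be any simple Lie algebra, let $\ell\ge1$, and let $S$, $\lambda$ and $\Omega$ be as in Section 2. Then
$$\sum_{n_{ap}\ge0}\frac{q^{\frac12\sum A_{ap,bp'}n_{ap}n_{bp'}+\sum\lambda_ap\,n_{ap}}}{\prod_{a,p}(q_{ap};q_{ap})_{n_{ap}}}
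=\frac1{\dim S\cdot(q)_\infty^{|\Delta_+|}}\sum_\mu\Theta(\mu+\rho_\kk),$$
where $1\le p\le k_a$, and $\mu$ runs over the highest weights of the irreducible summands of $U(\kk)\Omega$. For $\lambda=0$ the only $\mu$ is the highest weight of $S$, and the identity is \eqref{intro}.
\end{thm}

\begin{proof}
We count the basis \eqref{Q}. The choices of $\mathbf b$ and $u$ contribute $F^r\dim S$. Let $n_{ap}$ be the multiplicity of $(a,p)$ in $\pi$. Since $A_{ii}=2p_i$,
$$\sum_id_i=\tfrac12\sum_{i,j}A_{ij}+\sum_ip_i\lambda_{a_i}+\sum_im_i.$$
By (Q1) and (Q2), the sum of $q^{\sum m_i}$ over admissible $m$ is $\prod_{a,p}(q_{ap};q_{ap})_{n_{ap}}^{-1}$.

On the other hand, $M$ is the direct sum of the standard modules whose tops are the irreducible summands of $U(\kk)\Omega$. Now apply Lemma \ref{wk}.
\end{proof}

For simply laced $\g$, odd $\ell=2k+1$ and $\lambda=0$, the left side is the graded dimension of the principal subspace of the level $k$ vacuum module of the untwisted affinization \cite{Ge,BK}. Theorem \ref{identity} therefore extends the Feigin--Stoyanovsky evaluation to all types $A$, $D$, $E$. For instance, in type $E_8$ we have $\kk=\mathfrak{so}_{16}$, $S=\C^{16}$, $|\Delta_+|=120$ and $\kappa=2k+31$.

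\begin{ex}
For $\g=\mathfrak{sp}_4$ and $\ell=2$ we have $\kk=\mathfrak{gl}_2$ and $\kappa=5$, and the identity reads
$$\sum_{x,y,w\ge0}\frac{q^{x^2+2xy+2y^2+w^2-xw-2yw}}{(q)_x(q^2;q^2)_y(q^2;q^2)_w}=\frac{1-10q^2+10q^3+\cdots}{(q)_\infty^4}.$$
Both sides begin $1+4q+4q^2+10q^3$.
\end{ex}

\section{The Warnaar--Zudilin conjectures}

Let $\g=\mathfrak{sl}_N$ and $n=\lfloor N/2\rfloor$. For $v\in\mathbb R^n$ put
$$\Pi(v)=\prod_{i<j}(v_j^2-v_i^2)\quad(N\text{ even}),\qquad\Pi(v)=\prod_iv_i\prod_{i<j}(v_j^2-v_i^2)\quad(N\text{ odd}),$$
and
$$\theta_\kappa(v)=\sum_{m\in\Z^n}(-1)^{(N-1)(m_1+\dots+m_n)}\,\Pi(v+\kappa m)\,q^{\frac{\|v+\kappa m\|^2-\|v\|^2}{2\kappa}},$$
where $\|v\|^2=\sum v_i^2$. Let $\varrho(j)$ be the vector with coordinates $i-1+j$ for even $N$, and $i-\frac12+j$ for odd $N$, where $1\le i\le n$.

In the sums below, the indices $n_{ai}$ with $1\le a\le N-1$ and $1\le i\le k$ run over the nonnegative integers. With $C$ the Cartan matrix of type $A_{N-1}$, we write
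$$N_i^{(a)}=n_{ai}+\dots+n_{ak},\qquad Q=\tfrac12\sum_{a,b,i}C_{ab}N_i^{(a)}N_i^{(b)}.$$

\begin{cor}\label{wz}
For all $N\ge2$ and $k\ge1$,
\begin{align}
\sum\frac{q^Q}{\prod_{a,i}(q)_{n_{ai}}}&=\frac{\theta_{2k+N+1}(\varrho(\frac12))}{\Pi(\varrho(\frac12))\,(q)_\infty^{N(N-1)/2}},\label{w1}\\
\sum\frac{q^{Q+\sum_{a,i}(-1)^{a-1}N_i^{(a)}}}{\prod_{a,i}(q)_{n_{ai}}}&=\frac{\theta_{2k+N+1}(\varrho(k+\frac12))}{\Pi(\varrho(\frac12))\,(q)_\infty^{N(N-1)/2}},\label{w2}\\
\sum\frac{q^Q}{\prod_a\big((q^2;q^2)_{n_{ak}}\prod_{i<k}(q)_{n_{ai}}\big)}&=\frac{\theta_{2k+N}(\varrho(0))}{\Pi(\varrho(0))\,(q)_\infty^{N(N-1)/2}}.\label{w3}
\end{align}
\end{cor}

The parameter $k$ of \cite{WZ} is our $k+1$. For even $N$, identities \eqref{w1} and \eqref{w2} are Conjecture 1.1 of \cite{WZ}. For odd $N$, identity \eqref{w2} is Conjecture 2.2, and \eqref{w1} is the Feigin--Stoyanovsky theorem. Identity \eqref{w3} is Conjecture 2.4. The sign $(-1)^{a-1}$ is that of \cite[Theorem 1.2]{WZ}, and it is forced by the case $N=2$; the arXiv version of the conjectures displays $(-1)^a$.

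\begin{proof}
Here $\kk\cong\mathfrak{so}_N$, and we take $\mathfrak t$ to be spanned by the $X_{2i-1}(0)$. Their eigenvalues $v_i$ are the usual coordinates on weights of $\mathfrak{so}_N$. We have $|v|^2=\frac12\|v\|^2$, $\rho_\kk=\varrho(0)$, $P(v)=\Pi(v)/\Pi(\varrho(0))$ and $\kappa=\ell+N$.

The nonzero weights of $\mathfrak p$ are those of $\kk$ together with twice the nonzero weights of $\C^N$. So the hyperplanes \eqref{hyp} are given by $v_i\pm v_j\in\kappa\Z$ and $v_i\in\frac\kappa2+\kappa\Z$, and for odd $N$ also by $v_i\in\kappa\Z$.

For odd $N$ this gives $\widehat W=W_\kk\ltimes\kappa\Z^n$. For even $N$, the group $\widehat W$ consists of the maps $v\mapsto\bar wv+\kappa m$, where $\bar w$ is a signed permutation whose number of sign changes has the parity of $\sum m_i$. In this case $\Pi$ is invariant under sign changes. In both cases
$$\Theta(v)=\theta_\kappa(v)/\Pi(\varrho(0)).$$

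For $\ell=2k$ the module $S$ is trivial, and Theorem \ref{identity} gives \eqref{w3}.

Let $\ell=2k+1$. All weights of $S$ have coordinates $\pm\frac12$, so $S$ is a spin or half-spin module and $\dim S=\Pi(\varrho(\frac12))/\Pi(\varrho(0))$. The two half-spin modules give the same series. Taking $\lambda=0$ gives \eqref{w1}.

For \eqref{w2} take $\lambda_a=(-1)^{a-1}$. This is a weight of $\bigwedge^{\lceil N/2\rceil}\C^N$, and it satisfies \eqref{adm} with $J$ the set of odd nodes. In this exterior power the $\mathfrak t$-weights have coordinates in $\{0,\pm1\}$, and each weight $\eta\in\{\pm1\}^n$ has multiplicity one. The nonzero spaces $S_\eta$ are one-dimensional, and their indices form a single $W_\kk$-orbit.

So the weights $\frac\ell2\eta$ of $\Omega$ form one $W_\kk$-orbit. In the top of $V$ they have multiplicity one and maximal length. Hence $U(\kk)\Omega$ is irreducible, with highest weight $(\frac\ell2,\dots,\frac\ell2)$, up to the sign of one coordinate when $N$ is even. Thus $\mu+\rho_\kk=\varrho(k+\frac12)$ up to that sign, and Theorem \ref{identity} gives \eqref{w2}.
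\end{proof}

\end{document}
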